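\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbf A}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\NN}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title[Observations for planar equations with measurable coefficients]{Observations from measurable sets for planar parabolic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a parabolic equation in the plane with time-independent measurable coefficients is observable and null controllable from every space-time set of positive measure, provided the local contrast of the diffusion matrix is less than four. This covers all continuous coefficients, for which the result is false in higher dimensions. The proof replaces Carleman estimates by a positive expansion over non-intersecting paths.
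\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

The heat equation can be steered to zero by bounded controls supported in any space-time set of positive measure \cite{AEWZ}. Escauriaza, Montaner and Zhang \cite{EMZ} extended this to parabolic evolutions with time-independent analytic coefficients. For second order equations analyticity has since been relaxed. Building on \cite{LM}, observations from measurable sets were obtained for Lipschitz diffusion matrices in \cite{BM,LBM}, and the Laplacian with a bounded space-time potential is treated in \cite{WZ}.

How much regularity of the diffusion matrix is needed is an old question, even for open control regions \cite{Z}. The Carleman methods of \cite{LR,FI} require it to be essentially Lipschitz, apart from jumps across regular interfaces \cite{LRR}. In dimensions three and higher there is a reason for this. Filonov \cite{Fi} built a H\"older continuous matrix with a compactly supported eigenfunction, and observability then fails. In dimension one, measurable coefficients suffice \cite{AlE,AE}. In the plane, a single real elliptic equation with measurable coefficients has the unique continuation property, by the theory of quasiconformal maps \cite{AIM}. However, the usual passages from elliptic to parabolic equations add a variable or introduce a complex potential, and then that theory no longer applies. We know of no published result for general continuous coefficients in the plane.

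In this work we settle the planar problem for continuous coefficients and, more generally, for measurable coefficients of moderate contrast.

Throughout, $\Omega\subset\R^2$ is a bounded connected $C^1$ domain and $\A$ is a real, symmetric, measurable and uniformly elliptic matrix over $\Omega$. The density $\rho$ is measurable and lies between two positive constants. We set
\[
P=-\nabla\cdot(\A\nabla\ \cdot\ ),\qquad \LL=\rho^{-1}P,
\]
and let $\|\cdot\|$ be the norm of $L^2(\Omega,\rho\,dx)$. The Dirichlet eigenvalues and normalized eigenfunctions of $\LL$ are $\lambda_j$ and $e_j$. The letter $N$ denotes large constants which may change from line to line. We measure the contrast of $\A$ by a number $K\ge1$ such that each point of $\overline\Omega$ has a relative neighborhood and a constant matrix $\A_0>0$ with
\begin{equation}\label{E:K}
K^{-1}\A_0\le\A(x)\le K\A_0,\quad\text{for a.e. $x$ in that neighborhood.}
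\end{equation}

\begin{theorem}\label{T:1}
Assume that \eqref{E:K} holds with $K<2$ and let $\mathcal D\subset\Omega\times(0,T)$ be a measurable set with positive measure. Then there is $N$ such that the inequality
\[
\|u(T)\|\le N\int_{\mathcal D}|u(x,t)|\,dxdt
\]
holds for all solutions $u$ to
\begin{equation}\label{E:heat}
\begin{cases}
\rho\,\p_tu-\nabla\cdot(\A\nabla u)=0,&\text{in }\Omega\times(0,T),\\
u=0,&\text{on }\p\Omega\times(0,T),\\
u(0)=u_0,&\text{in }\Omega,
\end{cases}
\end{equation}
with $u_0$ in $L^2(\Omega)$.
\end{theorem}

\begin{remark}\label{R:1}
Theorem \ref{T:1} applies to every $\A$ continuous over $\overline\Omega$. It also applies to every measurable $\A$ with $I\le\A\le cI$ and $c<4$, for instance to two such materials mixed in an arbitrary geometry. In this second case $N$ depends only on $\Omega$, $\mathcal D$, $c$ and the bounds for $\rho$. It is therefore uniform under homogenization, as in the one-dimensional result \cite{LZ}.
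\end{remark}

The second result is a spectral inequality of Lebeau--Robbiano type, valid for any contrast. Its exponent can be taken below one when $K<2$.

\begin{theorem}\label{T:2}
Assume \eqref{E:K}, let $\beta>\max\{\frac{4+K}6,\frac K2\}$ and let $\omega\subset\Omega$ be a non-empty open set. Then there is $N$ such that
\[
\|u\|\le Ne^{N\Lambda^\beta}\|u\|_{L^2(\omega)},\quad\text{when } \Lambda>0\text{ and } u=\sum_{\lambda_j\le\Lambda}a_je_j .
\]
\end{theorem}

\begin{remark}
We do not know if Theorem \ref{T:1} holds for $K\ge2$, so the case of arbitrary bounded measurable coefficients is not settled here. We do not expect the exponents in Theorem \ref{T:2} to be optimal.
\end{remark}

As in \cite{AEWZ,EMZ}, the last step of the proof is the telescoping series method of \cite{Mi,PW}. We also use the following known form of the propagation of smallness for analytic functions; see \cite{V} and \cite[\S3]{AE}.

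\begin{lemma}\label{L:prop}
Let $\mathcal O\subset\C^n$ be a domain, $F\subset\mathcal O$ be compact and $c>0$. There are $N$ and $0<\theta<1$ such that
\[
\sup_F|f|\le N\Big(\sup_E|f|\Big)^\theta\Big(\sup_{\mathcal O}|f|\Big)^{1-\theta},
\]
when $f$ is holomorphic in $\mathcal O$ and $E\subset F\cap\R^n$ has measure at least $c$.
\end{lemma}

Solutions to \eqref{E:heat} are only H\"older continuous in space. The role of their analyticity is taken by the next lemma, our main tool. It gives a left inverse of $P+z\rho$ over a cylinder, that is, an annulus in logarithmic coordinates $(s,\theta)$. We write $\T=\R/2\pi\mathbb Z$ and identify $Pv$ with the functional $\phi\mapsto\int\A\nabla v\cdot\nabla\phi$.

\begin{lemma}\label{L:key}
Let $K\ge1$ and $0<a<2/K$. There is $N=N(K,a)$ with the following property. Let $m\ge N$ be an integer, $1\le L\le m$ and $M=(0,L)\times\T$. Let $\A$ and $\rho$ be measurable over $M$, with $K^{-1}I\le\A\le KI$ and $0\le\rho\le1$. Then there are holomorphic functions $D(z)\in\C$ and $X(z):H^1(M)^*\to H^1(M)$ over the strip $|\re z|<m^a$, with $D(0)=1$, and a convex function $\psi$ on $(-m^a,m^a)$, such that for $z=\lambda+i\xi$,
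\begin{gather}
X(z)(P+z\rho)v=D(z)v,\quad\text{when } v\in H^1_0(M),\label{E:k1}\\
\begin{gathered}
|D(z)|\le Ne^{\psi(\lambda)},\qquad D(\lambda)\ge N^{-1}e^{\psi(\lambda)},\\
\|X(z)\|\le e^{NmL+\psi(\lambda)},\qquad|\psi'|\le NL\log m,
\end{gathered}\label{E:k2}\\
\|X(\lambda)f\|_{H^1(\{s<L-N\})}\le e^{-m}D(\lambda)\|f\|_{H^1(M)^*},\ \text{when }\operatorname{supp}f\subset\{s\ge L-1\}.\label{E:k3}
\end{gather}
\end{lemma}

The bounds in \eqref{E:k2} do not depend on $\im z$, and for $K<2$ the strip is much wider than $m$. To obtain them we write $D$, after discretization, as a positive combination of Dirichlet determinants over the complements of $2m+1$ disjoint paths which cross the cylinder. This is the total positivity of planar networks of Curtis, Ingerman and Morrow \cite{CIM} and Fomin \cite{Fo}. The individual determinants are positive unless the paths leave a large hole. We exclude holes by studying real potentials, which we remove by dividing by a positive solution off the nodal set, an idea of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}. The frequencies where $\psi$ has corners are removed with a polynomial in $\LL$, in the spirit of Haraux \cite{H}. The passage to measurable sets uses a subdivision argument for doubling indices like those in \cite{LM}.

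Section \ref{S:2} proves Lemma \ref{L:key}, Section \ref{S:3} proves Theorem \ref{T:2} and Section \ref{S:4} proves Theorem \ref{T:1}. Section \ref{S:5} gives the applications to control theory.

\section{Proof of Lemma \ref{L:key}}\label{S:2}

Extend $\A$ by $I$ and $\rho$ by zero outside $M$. It suffices to treat a smooth $\A$ which equals $I$ for $s\notin(-1,L+1)$, with constants depending only on $K$ and $a$. Indeed, under mollification of $\A$ the functionals $Pv$ converge in norm, and by Montel's theorem we may take limits of $D$ and $\psi$ and weak limits of $X$. Throughout the section $m$ is large and
\[
\e=\tfrac15\left(\tfrac2K-a\right),\qquad r=m^{\e-1/K},\qquad\ell=m^\e r,\qquad U=\ell^{-2}\sqrt{\log m}.
\]
Thus $\ell$, $Ur^2$ and $m^a\ell^2$ are bounded by negative powers of $m$.

Set $M^*=[-3,L+3]\times\T$ and $\CC=(-R,L+R)\times\T$, where the large number $R=R(K)$ is fixed below. Let $\p_0\CC$ and $\p_1\CC$ be the left and right boundary circles, and $\mathcal T_m$ the trigonometric polynomials of degree at most $m$. For $V$ supported in $\overline M$ and $f$ supported in $M^*$, consider the problem
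\begin{equation}\label{E:P}
\begin{cases}
(P+V)w=f,&\text{in }\CC,\\
w=0,\ \ \p_sw\perp\mathcal T_m,&\text{on }\p_0\CC,\\
w\in\mathcal T_m,&\text{on }\p_1\CC.
\end{cases}
\end{equation}
When it is well posed we write $w=G^Vf$, and we set $G=G^0$.

Suppose that the Dirichlet problem for $P+V$ in $\CC$ is well posed, with Green operator $\Gamma^V$. For $p\in\mathcal T_m$, let $\Pi_Vp$ be the solution with boundary values $0$ on $\p_0\CC$ and $p$ on $\p_1\CC$. Let $H_Vp$ and $\Theta_Vf$ be the projections onto $\mathcal T_m$ of the traces of $\p_s\Pi_Vp$ and $\p_s\Gamma^Vf$ on $\p_0\CC$. Then \eqref{E:P} is well posed if and only if the matrix $H_V$ is invertible, and
\begin{equation}\label{E:G}
G^V=\Gamma^V-\Pi_VH_V^{-1}\Theta_V.
\end{equation}

We first study real potentials. Recall that a non-zero real function orthogonal to $\mathcal T_m$ changes sign at least $2m+2$ times.

\begin{lemma}\label{L:harm}
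Let $\CC'=(0,L')\times\T$, $L'\ge2$, $\zeta=s+i\theta$ and $\zeta_0\in\CC'$. Assume that $h$ is real, harmonic in $\CC'\setminus\{\zeta_0\}$ and continuous up to $\p\CC'$, and that $h+\frac c{2\pi}\log|\zeta-\zeta_0|$ is bounded near $\zeta_0$. Assume that on $\p_0\CC'$, $h=0$ and $\p_sh$ changes sign at least $2m+2$ times, while on $\p_1\CC'$, $h=p\circ\vartheta$ with $p\in\mathcal T_m$ and $\vartheta$ a homeomorphism of $\T$. Then $c\ne0$ and
\[
\p_sh-i\p_\theta h=-\frac c{2\pi}\,\frac{e^{g(\zeta)-g(\zeta_0)}}{e^{\zeta-\zeta_0}-1},
\]
where $g(\zeta)-(m+1)\zeta$ is holomorphic in $\CC'$ and $|g'(\zeta)-m-1|\le Nme^{-d}$ at distance $d\ge1$ from $\p\CC'$.
\end{lemma}

\begin{proof}
We may assume that $\vartheta$ is an analytic diffeomorphism, because the sign changes persist under uniform approximation of $\vartheta$ and the conclusion passes to the limit. Then $F=\p_sh-i\p_\theta h$ is meromorphic near $\overline{\CC'}$ with at most one simple pole. On $\p_0\CC'$ it is real and has at least $2m+2$ zeros. On $\p_1\CC'$ write $F=be^{i\alpha}$, with $b$ real and $\alpha$ continuous. There $\im F$ vanishes either identically or at no more than $2m$ points. Hence $\alpha$ increases by at most $2m\pi$ over a period, and its oscillation over a period is at most $Nm$.

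By the argument principle, with boundary zeros counted one half, the number of zeros minus the number of poles is at most $m$. So the pole is present, $F$ has exactly $2m+2$ zeros on $\p_0\CC'$ and no others, and it winds $m$ times along $\p_1\CC'$. Therefore
\[
\log\big[(e^{\zeta-\zeta_0}-1)F(\zeta)\big]-(m+1)\zeta=\sum_{k\in\mathbb Z}c_ke^{k\zeta}
\]
is single valued, and its imaginary part has oscillation at most $Nm$ on the circles close to either end. Its Fourier coefficients on these circles give $|c_k|e^{kL'}+|c_{-k}|\le Nm$ for $k\ge1$. The lemma follows.
\end{proof}

Let $\Gamma_B$ denote the Dirichlet Green function of $P$ in an open set $B$. The difference of two Green functions with the same pole is continuous at the pole.

\begin{lemma}\label{L:real}
Let $V$ be real, supported in $\overline M$, with $|V|\le2U$. Then \eqref{E:P} is well posed and for $x,y\in M^*$,
\begin{gather}
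|G^V(x,y)|\le e^{NmL}\big(1+\big|\log|x-y|\big|\big),\label{E:r1}\\
|G^V(x,y)|\le e^{-2m},\quad\text{when }s(y)-s(x)\ge N,\label{E:r2}\\
N^{-1}\log m\le(\Gamma_B-G^V)(y,y)\le N\log m,\quad\text{when }B_\ell(y)\subset B\subset B_{4\ell}(y).\label{E:r3}
\end{gather}
Moreover, $\|H_V^{-1}\|\le e^{NmL}$ whenever $H_V$ is defined.
\end{lemma}

\begin{proof}
Call a set \emph{$t$-dense} if it meets every closed disc of radius $t$ centered in $M^*$. Assume for the moment that \eqref{E:P} is well posed, fix $y\in M^*$, and assume that the zero set $Z$ of $w=G^V(\cdot,y)$ is $2r$-dense. We show that the estimates hold and that $Z$ is in fact $r$-dense.

For each $x\in\overline M$ there is a disc $B_r(x_0)\subset B_{7r}(x)$ with $x_0\in Z$ and $y\notin B_r(x_0)$. Since $Ur^2$ is small, the maximum principle holds there, so $Z$ meets every circle about $x_0$ of radius less than $r$. Hence $Z$ has capacity bounded below in $B_{14r}(x)$. Let $\phi\in H^1_0(\CC\setminus Z)$ solve $P\phi=1_M$ in $\CC\setminus Z$. The boundary estimate of Wiener type gives $\phi\le(1-N^{-1})\sup\phi+Nr^2$ near $\overline M$, and then $\sup\phi\le Nr^2$ by the maximum principle. A Neumann series now yields $\varphi$ with
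\[
(P+V)\varphi=0\ \text{in }\CC\setminus Z,\qquad\varphi-1\in H^1_0(\CC\setminus Z),\qquad|\varphi-1|\le NUr^2.
\]
The quotient $v=w/\varphi$ verifies $-\nabla\cdot(\varphi^2\A\nabla v)=\varphi(y)\delta_y$ in all of $\CC$. This is clear near $y$. For a test function $\eta$ vanishing near $y$, we have $w\eta\in H^1_0(\CC\setminus Z)$ and
\[
\int\varphi^2\A\nabla v\cdot\nabla\eta=\int\A\nabla w\cdot\nabla(\varphi\eta)-\int\A\nabla\varphi\cdot\nabla(w\eta)=0.
\]

The eigenvalues of $\varphi^2\A$ lie in $[K_1^{-1},K_1]$, where $K_1\to K$ as $m\to\infty$. So $v$ and its local stream functions form $K_1$-quasiregular maps with a common Beltrami coefficient. By the measurable Riemann mapping theorem \cite{AIM}, $v=h\circ\chi$, where $\chi$ is a $K_1$-quasiconformal map onto a cylinder $\CC'$, taking $\p_0\CC$ to $\p_0\CC'$, and $h$ is harmonic off $\zeta_0=\chi(y)$. By reflection $\chi$ extends to a quasiconformal map of $\R\times\T\simeq\C\setminus\{0\}$. The standard distortion theorems show that $\chi$ and $\chi^{-1}$ are H\"older continuous at distances below one, with exponent $1/K_1$ and constant $N$, and that
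\[
K_1^{-1}t-N\le\re\big(\chi(x)-\chi(x')\big)\le K_1t+N,\quad\text{when }t=s(x)-s(x')\ge0.
\]

By unique continuation $\p_sw\not\equiv0$ on $\p_0\CC$, so it changes sign at least $2m+2$ times. By Hopf's lemma the same is true of $\p_sh$. Thus Lemma \ref{L:harm} applies, with $c=\varphi(y)$. Choose $R_0$ so that $|g'-m|\le m/100$ at distance at least $R_0$ from $\p\CC'$, and then $R$ so that $\chi(M^*)$ is at distance at least $R_0+15$ from $\p\CC'$. Set $W(\zeta)=|e^{g(\zeta)-g(\zeta_0)}|\min\{1,e^{-\re(\zeta-\zeta_0)}\}$. For $R_0\le s\le L'-R_0$,
\[
|\nabla h|\approx W\big(1+|\zeta-\zeta_0|^{-1}\big),\quad W(\zeta_0)=1,\quad\p_s\log W\ge\tfrac m2,\quad|\nabla\log W|\le2m.
\]
By reflection and the maximum modulus principle, $|\nabla h|\le N\max_{s=R_0}W$ for $s\le R_0$, and the same bound follows for $|h|$. Now integrate along horizontal lines, going around $B_{1/m}(\zeta_0)$ and entering it radially. This gives
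\begin{equation}\label{E:h}
|h(\zeta)|\le NW(\zeta)\Big(1+\log^+\frac1{m|\zeta-\zeta_0|}\Big),\quad\text{when }R_0+13\le s\le L'-R_0,
\end{equation}
and \eqref{E:r1} and \eqref{E:r2} follow.

Let $B'=\chi^{-1}(B_{1/m}(\zeta_0))$, so that $B_{m^{-N}}(y)\subset B'\subset B_r(y)$. On $\p B'$ we have $|w|\le N$, while $\Gamma_B(x,y)\approx\log(\ell/|x-y|)\approx\log m$. In $B'$, $P(\Gamma_B(\cdot,y)-w)=Vw$, and by \eqref{E:h} the Green potential of $Vw$ in $B'$ is at most $NUr^2\log m$. This proves \eqref{E:r3}.

Suppose that $h$ has no zero in a disc of radius $t\in[2/m,1]$ centered in $\chi(M^*)$. That disc contains some $B_{t/2}(\zeta)$ which misses $\zeta_0$. Harnack's inequality and \eqref{E:h} give
\[
e^{mt/8}W(\zeta)\le W(\zeta+t/4)\le N|\nabla h(\zeta+t/4)|\le Nt^{-1}|h(\zeta)|\le NmW(\zeta).
\]
So $t\le Nm^{-1}\log m$. Since $N(m^{-1}\log m)^{1/K_1}\le r$, the set $Z$ is $r$-dense.

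Next we remove the provisional assumptions. For $V=0$ we take $\varphi=1$ and no density is needed. A non-zero solution of \eqref{E:P} with $f=0$ would then contradict Lemma \ref{L:harm} with $c=0$. So $H_0$ is invertible and all the conclusions hold. Suppose that they hold for $tV$ and all $y\in M^*$, where $0\le t<1$. By \eqref{E:r1} and a Neumann series, \eqref{E:P} remains well posed for $t'V$, with $t'$ in an interval about $t$ whose length does not depend on $t$, and $G^{t'V}(\cdot,y)$ depends continuously on $t'$. The $r$-density of its zero set is a closed condition on $t'$. It is also open: it implies that the function takes both signs in each disc of radius $2r$ centered in $M^*$, this persists for nearby $t'$, and $2r$-density improves to $r$-density. We reach $t=1$ in finitely many steps.

Finally, given $q\in\mathcal T_m$, let $w_0$ be the harmonic function with Cauchy data $(0,q)$ on $\p_0\CC$, cut off to zero over $-3<s<-2$. Then $H_V^{-1}q$ is the trace on $\p_1\CC$ of $w_0-G^VPw_0$. By \eqref{E:r1} this function is bounded by $e^{NmL}\|q\|_{L^2(\T)}$ for $L+1<s<L+3$. Its Fourier coefficients solve $w_k''=k^2w_k$ for $s>L+1$, which gives the last claim.
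\end{proof}

To reach complex potentials we discretize. Since $\A$ is smooth, isothermal coordinates map $\overline\CC$ smoothly onto a straight cylinder in which $\A$ becomes scalar. Take there a rectangular grid of mesh $\delta$, cut each rectangle along a diagonal, and consider continuous piecewise linear functions $f$. For these, $\int\A\nabla f\cdot\nabla f$ is a combination with positive weights of the squared increments of $f$ along the horizontal and vertical edges. Let $\mathsf P$ be the matrix of this quadratic form. Let $\mathsf V$ be the diagonal matrix of the form $\int V\bar f^2$, where $\bar f$ is constant on each dual rectangle and agrees with $f$ at the vertices. All integrals and distances refer to the original coordinates. We write $I$ for the set of interior vertices, and a subscript for the restriction of a matrix to a set of vertices.

For vertices $\alpha\in\p_0\CC$ and $\beta\in\p_1\CC$, identified with their angles $\theta$, define
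\[
\mathsf K_V(\alpha,\beta)=\mathsf P_{\alpha I}(\mathsf P+\mathsf V)_I^{-1}\mathsf P_{I\beta},\qquad
\mathsf H_V=\Big(\frac1{2\pi}\sum_{\alpha,\beta}e^{-ik\alpha}\,\mathsf K_V(\alpha,\beta)\,e^{il\beta}\Big)_{|k|,|l|\le m}.
\]
This is the finite element version of $H_V$. Let $\mathsf G^V$ and $\mathsf\Gamma_B$ be those of $G^V$ and $\Gamma_B$, regarded as operators with piecewise constant kernels. Up to a constant factor, the determinant of the discrete problem \eqref{E:P} is
\begin{equation}\label{E:Dm}
\mathsf D_m(V)=\det(\mathsf P+\mathsf V)_I\,\det\mathsf H_V=\mathsf D_m(0)\det(1+\mathsf GV).
\end{equation}

We let $\delta\to0$ with all other data fixed, and no rate of convergence is needed. The usual convergence of finite elements gives $\mathsf H_V\to H_V$. It also gives $\mathsf G\to G$ and $\mathsf\Gamma_B\to\Gamma_B$ in operator norm when $B$ is a disc. The $k$-th singular values are $O(1/k)$ uniformly in $\delta$, so the convergence holds in the Hilbert--Schmidt norm $\|\cdot\|_2$. Further,
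\begin{equation}\label{E:tr}
\tr\big(1_Q(\mathsf\Gamma_B-\mathsf G^V)\big)\longrightarrow\int_Q(\Gamma_B-G^V)(y,y)\,dy,\quad\text{when }Q\Subset B\subset M^*,
\end{equation}
uniformly over compact families of potentials as in Lemma \ref{L:real}. Indeed, $\mathsf G-\mathsf G^V=\mathsf GV\mathsf G^V$ converges in trace norm. The kernel of $\mathsf\Gamma_B-\mathsf G$ is discrete harmonic in each variable inside $B$, so by the interior estimates for difference equations it converges locally uniformly. All of the above and Lemma \ref{L:holes} below remain true with $\mathcal T_{m-1}$ in place of $\mathcal T_m$.

\begin{lemma}\label{L:paths}
Let $\gamma$ range over the families of $2m+1$ disjoint self-avoiding grid paths which join $\p_0\CC$ to $\p_1\CC$ through $I$. There are $c(\gamma)>0$ such that for all complex $V$,
\begin{equation}\label{E:paths}
\mathsf D_m(V)=\sum_\gamma c(\gamma)\det(\mathsf P+\mathsf V)_{I\setminus\gamma}.
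\end{equation}
Let $\mathsf M_m(V)$ be the sum of the moduli of these terms. Then $\det(\mathsf P+\mathsf V)_I$ times any minor of $\mathsf H_V$ of order $2m-1$ has modulus at most $N^m\mathsf M_{m-1}(V)$.
\end{lemma}

\begin{proof}
Take vertices $\alpha_1<\dots<\alpha_n$ and $\beta_1<\dots<\beta_n$ in $[0,2\pi)$. By Schur's formula,
\[
\det(\mathsf P+\mathsf V)_I\,\det\big(\mathsf K_V(\alpha_i,\beta_j)\big)=(-1)^n\det\begin{pmatrix}0&\mathsf P_{\alpha I}\\ \mathsf P_{I\beta}&(\mathsf P+\mathsf V)_I\end{pmatrix}.
\]
Each permutation contributing to the last determinant splits into disjoint paths from $\alpha_i$ to $\beta_{\pi(i)}$ and a permutation of the remaining vertices. A path with $k$ edges contributes $k$ negative entries and the sign $(-1)^{k-1}$. So the right hand side is the sum, over these families $\gamma$, of $\operatorname{sgn}(\pi)\det(\mathsf P+\mathsf V)_{I\setminus\gamma}$ times the product of the weights of the edges of $\gamma$. Disjoint paths across a cylinder preserve the cyclic order. Hence $\pi$ is a power of an $n$-cycle, and it is even when $n$ is odd.

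Now \eqref{E:paths} follows from the Cauchy--Binet formula with $n=2m+1$, since
\[
\det\big(e^{ik\alpha_j}\big)_{|k|\le m,\ j\le n}=\prod_{j<j'}2i\sin\frac{\alpha_{j'}-\alpha_j}2
\]
has constant argument. For a minor of order $2m-1$, two exponents $k$ are omitted. The resulting determinant is the Vandermonde determinant times a unimodular factor and a $2\times2$ determinant of elementary symmetric functions of the $e^{i\alpha_j}$. The latter is bounded by $N^m$, which gives the second claim.
\end{proof}

\begin{lemma}\label{L:holes}
There is $\nu=NL\ell^2$ such that, for $\delta$ small, $|\lambda|\le3m^a$ and $\xi\in\R$,
\[
\mathsf M_m\big((\lambda+i\xi)\rho\big)\le2e^{\nu\xi^2}\mathsf D_m(\lambda\rho),
\]
and $e^{\nu\lambda^2}\mathsf D_m(\lambda\rho)$ is within a factor two of a log-convex function of $\lambda$.
\end{lemma}

\begin{proof}
Divide $M$ into $n_0\le NL\ell^{-2}\le Nm^3$ rectangular cells $Q$ with sides between $\ell/2$ and $\ell$. Let $Q^*$ be the concentric disc of radius $3\ell$, and let $\mathcal E(\gamma)$ be the set of cells with $Q^*\cap\gamma=\emptyset$. For a set $S$ of $|S|$ cells put
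\[
V_S=\lambda\rho+U1_S,\qquad t_S=U\sum_{Q\in S}\tr(1_Q\mathsf\Gamma_{Q^*}).
\]
By Lemma \ref{L:real}, for $\delta$ small $\mathsf D_m$ does not vanish on the segments from $0$ to $V_\emptyset$ and from $V_\emptyset$ to $V_S$, so it is positive there. Its logarithmic derivative along the second segment is $U\tr(1_S\mathsf G^V)$. Hence \eqref{E:r3} and \eqref{E:tr} give
\begin{equation}\label{E:small}
0<e^{-t_S}\mathsf D_m(V_S)\le p^{|S|}\mathsf D_m(V_\emptyset),\quad\text{with }p=\exp\big(-N^{-1}\log^{3/2}m\big).
\end{equation}

Next fix $\gamma$ and $S\supset\mathcal E(\gamma)$, and set $\mathsf B=(\mathsf P+\mathsf V_S)_{I\setminus\gamma}$. If $Q\notin S$, a path crosses $2Q^*\setminus Q^*$, so $\int_Q\bar f^2\le N\ell^2\int_{2Q^*}|\nabla f|^2$ when $f$ vanishes on $\gamma$. Since $|\lambda|\ell^2$ is small,
\[
\langle\mathsf Bf,f\rangle\ge N^{-1}\int_\CC|\nabla f|^2+N^{-1}\ell^{-2}\int_M\bar f^2.
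\]
For a function $b$ let $T_b=\mathsf B^{-1/2}\mathsf b\,\mathsf B^{-1/2}$, where $\mathsf b$ is its diagonal matrix. Given a set of cells $S'$, subdivide them and use Poincar\'e's inequality on each piece. By the min-max principle, the $k$-th eigenvalue of $T_{1_{S'}}$ is at most $N\ell^2\min\{1,|S'|/k\}+O(\delta^2)$. There are $O(\delta^{-2})$ eigenvalues, so for small $\delta$ and a suitable $\nu=NL\ell^2$,
\begin{equation}\label{E:HS}
\|T_{1_{S'}}\|_2^2\le N\ell^4|S'|,\qquad\|T_\rho\|_2^2\le2\nu.
\end{equation}
If $Q\in\mathcal E(\gamma)$, functions supported in $Q^*$ vanish on $\gamma$. Therefore $\mathsf B^{-1}$ dominates the discrete Dirichlet Green operator of $P+2U$ in $Q^*$, and
\[
\tr T_{1_Q}\ge\tr(1_Q\mathsf\Gamma_{Q^*})-2U\|\mathsf\Gamma_{Q^*}\|_2^2\ge\tr(1_Q\mathsf\Gamma_{Q^*})-NU\ell^4.
\]
Apply the inequality $|\det(1+T)|\le\exp(\re\tr T+\frac12\|T\|_2^2)$ to $T=-UT_{1_{S'}}+i\xi T_\rho$, and recall that $U^2\ell^4=\log m$. For $S'\subset\mathcal E(\gamma)\subset S$ and $V=V_{S\setminus S'}+i\xi\rho$, we get
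\begin{equation}\label{E:comp}
|\det(\mathsf P+\mathsf V)_{I\setminus\gamma}|\le e^{\nu\xi^2}m^{N|S'|}e^{-t_{S'}}\det(\mathsf P+\mathsf V_S)_{I\setminus\gamma}.
\end{equation}

Consider the sums of positive terms
\[
Z_S=e^{-t_S}\sum_{\mathcal E(\gamma)\subset S}c(\gamma)\det(\mathsf P+\mathsf V_S)_{I\setminus\gamma},\qquad\Xi=\max_Sp^{-|S|}Z_S.
\]
Group the other terms of $\mathsf D_m(V_S)$ according to $S''=S\cup\mathcal E(\gamma)$. By \eqref{E:comp},
\[
\big|e^{-t_S}\mathsf D_m(V_S)-Z_S\big|\le\sum_{S''\supsetneq S}m^{N|S''\setminus S|}Z_{S''}\le\big[(1+m^Np)^{n_0}-1\big]p^{|S|}\Xi\le\tfrac14p^{|S|}\Xi.
\]
Together with \eqref{E:small}, this yields $\Xi\le\frac43\mathsf D_m(V_\emptyset)$ and $|\mathsf D_m(V_\emptyset)-Z_\emptyset|\le\frac13\mathsf D_m(V_\emptyset)$. Using \eqref{E:comp} once more,
\[
\mathsf M_m\big((\lambda+i\xi)\rho\big)\le e^{\nu\xi^2}\sum_Sm^{N|S|}Z_S\le\tfrac54e^{\nu\xi^2}\Xi\le2e^{\nu\xi^2}\mathsf D_m(\lambda\rho).
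\]
Finally, when $\mathcal E(\gamma)=\emptyset$, the second derivative in $\lambda$ of $\log\det(\mathsf P+\mathsf V_\emptyset)_{I\setminus\gamma}$ is $-\|T_\rho\|_2^2\ge-2\nu$. So $e^{\nu\lambda^2}Z_\emptyset$ is a sum of log-convex functions, and is log-convex.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:key}]
With the regularized determinant $\det_2$ (see \cite[Ch. 9]{Si}), define the entire functions
\[
D(z)=e^{\nu z^2}{\det}_2(1+zG\rho),\qquad X(z)=D(z)(1+zG\rho)^{-1}G=D(z)G^{z\rho}.
\]
The identity \eqref{E:k1} holds because $v$, extended by zero, verifies the boundary conditions in \eqref{E:P}. The kernel $G^{\lambda\rho}(x,y)$ solves the equation in each variable off the diagonal, so \eqref{E:k3} follows from \eqref{E:r2} and Caccioppoli's inequality.

By \eqref{E:Dm}, $D(z)$ is the limit of $e^{\nu z^2-z\tr(\mathsf G\rho)}\mathsf D_m(z\rho)/\mathsf D_m(0)$, and $\tr(\mathsf G\rho)$ is real. By Lemma \ref{L:holes}, for $|\lambda|<3m^a$ we have $|D(z)|\le2D(\lambda)$ and $|\log D(\lambda)-\psi(\lambda)|\le\log2$ for some convex $\psi$. By \eqref{E:r3},
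\[
\Big|\frac{D'(\lambda)}{D(\lambda)}\Big|=\Big|2\nu\lambda+\int_M(G^{\lambda\rho}-G)(y,y)\rho(y)\,dy\Big|\le NL\log m.
\]
By convexity, $|\psi'|\le NL\log m$ for $|\lambda|\le2m^a$.

It remains to bound $X$. Let $\xi\ne0$, $D(z)\ne0$, and let $\lambda$ avoid the discrete set where $H_{\lambda\rho}$ is undefined. Expand each cofactor of $\mathsf H_{z\rho}$ along a row and apply Lemmas \ref{L:paths} and \ref{L:holes}:
\[
|\mathsf D_m(z\rho)|\,\|\mathsf H_{z\rho}^{-1}\|\le N^m\|\mathsf H_{z\rho}\|\,\mathsf M_{m-1}(z\rho)\le N^m\|\mathsf H_{z\rho}\|\,e^{\nu\xi^2}\mathsf D_{m-1}(\lambda\rho).
\]
By Jacobi's formula, $\mathsf D_{m-1}(\lambda\rho)/\mathsf D_m(\lambda\rho)$ is a $2\times2$ minor of $\mathsf H_{\lambda\rho}^{-1}$. Letting $\delta\to0$ and using the last claim of Lemma \ref{L:real}, we obtain
\[
|D(z)|\,\|H_{z\rho}^{-1}\|\le e^{NmL}\|H_{z\rho}\|\,D(\lambda).
\]
The Dirichlet problem is self-adjoint, so $\Gamma^{z\rho}$, $\Pi_{z\rho}$, $\Theta_{z\rho}$ and $H_{z\rho}$ have norms at most $m^N(1+|\xi|^{-1})$ in the energy spaces. From \eqref{E:G} and continuity,
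\[
\|X(z)\|\le e^{NmL+\psi(\lambda)}\big(1+|\xi|^{-1}\big)^3,\quad\text{when }|\lambda|\le2m^a.
\]
Averaging the subharmonic function $\log\|X\|$ over unit discs removes the last factor and completes \eqref{E:k2}.
\end{proof}

\section{Observability for sums of eigenfunctions}\label{S:3}

We first chain the operators of Lemma \ref{L:key}, so as to recover an eigenfunction from its values on a small disc.

\begin{lemma}\label{L:chain}
Assume \eqref{E:K}, let $0<a<2/K$ and let $F\subset\Omega$ be compact. There is $N$ such that the following holds when $N\le L\le m$ and $B$ is a disc of radius $e^{-L}$ centered in $F$. There are holomorphic functions $D(z)$ and $Y(z):H^1(B)\to L^2(\Omega)$ over $|\re z|<m^a$, and a convex $\psi$, which verify \eqref{E:k2} with $Y$ in place of $X$, and
\begin{equation}\label{E:rec}
\|Y(\lambda_j)(e_j|_B)-D(\lambda_j)e_j\|\le e^{-m}D(\lambda_j),\quad\text{when }\lambda_j<m^a.
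\end{equation}
\end{lemma}

\begin{proof}
Near each point of $\overline\Omega$, a linear change of variables and a division by a constant turn $\A_0$ into $I$. At a boundary point we also flatten $\p\Omega$ by a $C^1$ map whose differential there is a rotation, and we reflect the eigenfunctions oddly. After increasing $K$ slightly, we get charts where $Pe_j=\lambda_j\rho e_j$ over a full disc, with $K^{-1}I\le\A\le KI$ and $\rho$ bounded.

Take a small disc $B_t(x_0)$ in a chart and set $x=x_0+te^{s-L}(\cos\theta,\sin\theta)$. The equation keeps its form over $M=(0,L)\times\T$, with the same $K$ and the density $\tilde\rho=|x-x_0|^2\rho\le1$. Let $\eta\in C_0^\infty(0,L)$ equal one on $[1,L-1]$. If $Pv=\lambda\tilde\rho v$, then
\begin{equation}\label{E:cut}
(P-\lambda\tilde\rho)(\eta v)=f_0v+f_1v,\qquad\langle f_iv,\phi\rangle=\int\A\nabla\eta\cdot(v\nabla\phi-\phi\nabla v),
\end{equation}
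where the integral is over $s<1$ for $i=0$ and over $s>L-1$ for $i=1$. Let the cutoff $\eta_0$ vanish for $s\le1$ and equal one for $s\ge2$. Apply Lemma \ref{L:key} with $2m$ and set
\[
Y(z)v=D(-z)(1-\eta_0)v+\eta_0X(-z)f_0v.
\]
This uses only the values of $v$ on the disc $\{s<2\}$. By \eqref{E:k1} and \eqref{E:k3}, the triple $D(-z)$, $Y(z)$, $\psi(-\lambda)$ has the required properties, with $H^1(B_{t/N}(x_0))$ in place of $L^2(\Omega)$. Here $N$ does not depend on $L$. In this situation we say that $B_{t/N}(x_0)$ is recovered from the small disc.

Recovery is transitive when the second step is between fixed sets. Indeed, the triple $D_1D_2$, $Y_2Y_1$, $\psi_1+\psi_2$ works, because
\[
Y_2Y_1e_j-D_1D_2e_j=Y_2(Y_1e_j-D_1e_j)+D_1(Y_2e_j-D_2e_j),
\]
provided we use $2m$ in the second step and a large multiple of $m$ in the first. The points of $\overline\Omega$ with a relative neighborhood recovered from a given disc therefore form an open and closed set, which is $\overline\Omega$. We glue finitely many such neighborhoods by a partition of $\Omega$, multiplying each $Y$ by the functions $D$ of the others. Finally, the first step recovers from $B$ a disc of fixed radius, and this contains one of finitely many fixed discs.
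\end{proof}

Let $\mathcal H_\Lambda$ be the span of the $e_j$ with $\lambda_j\le\Lambda$. Its dimension is at most $N\Lambda$. For $u\in\mathcal H_\Lambda$ set
\begin{equation}\label{E:vec}
u_k=(2\Lambda)^{-k}\LL^ku,\qquad\mathbf u=(u_k)_{k\ge0},\qquad|\mathbf u(x)|=\sup_k|u_k(x)|.
\end{equation}
Since $\|e^{-t\LL}\|_{L^2\to L^\infty}\le Nt^{-1/2}$, we have $\|u_k\|_{L^\infty(\Omega)}\le N2^{-k}\sqrt\Lambda\,\|u\|$.

\begin{lemma}\label{L:disc}
Let $\beta$ be as in Theorem \ref{T:2} and $F\subset\Omega$ be compact. For $\Lambda\ge N$, $u\in\mathcal H_\Lambda$ and every disc $B$ centered in $F$ with radius $\exp(-\log^5\Lambda)$,
\[
\|u\|\le e^{\Lambda^\beta}\sup_k\|u_k\|_{L^2(B)}.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:chain} to $\frac12B$, with $a$ close to $2/K$ and $m=\lceil(\Lambda\log\Lambda)^{1/a}\rceil$. Then $\|Y(z)\|\le e^{\mu+\psi(\re z)}$ with $\mu=\Lambda^{1/a}\log^N\Lambda$, and the oscillation of $\psi'$ is at most $\kappa=\log^N\Lambda$. For $v=\sum a_je_j\in\mathcal H_\Lambda$ put
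\[
[v]=\max_j|a_j|,\qquad O(v)=\sup_k\|v_k\|_{H^1(\frac12B)}.
\]
Note that $O((\LL-t)v)\le3\Lambda O(v)$ for $0\le t\le\Lambda$. By Caccioppoli's inequality it suffices to bound $[u]$ by $O(u)$.

Fix $t\in[0,\Lambda]$ and let $\psi_t\ge0$ be $\psi$ minus a supporting line at $t$. Multiplying $D$ and $Y$ by the exponential of an affine function, we may replace $\psi$ by $\psi_t$. We claim that there is $N_0$ such that
\begin{equation}\label{E:star}
[v]\le\Lambda^{2n}O(v)+(N_0/w)^n\big[(\LL-t)^nv\big],
\end{equation}
whenever $1\le w\le\frac12\Lambda\log\Lambda$ and $n\ge\mu+\max_{|\lambda-t|\le w}\psi_t(\lambda)$.

Indeed, let $\mathcal P(z)=\sum_{k<n}Y_k(z-t)^k$ be the Taylor polynomial of $Y$ at $t$, so that $\|Y_k\|\le e^nw^{-k}$. Then
\[
\Big\|\sum_ja_j\mathcal P(\lambda_j)e_j\Big\|=\Big\|\sum_{k<n}Y_k(\LL-t)^kv\Big\|\le n(3e\Lambda)^nO(v).
\]
The quantity $2n(2e|\lambda_j-t|/w)^n$ bounds $\|\mathcal P(\lambda_j)-Y(\lambda_j)\|$ when $|\lambda_j-t|\le w/2$, and it bounds $\|\mathcal P(\lambda_j)\|$ for the other $j$. By \eqref{E:rec} and orthogonality, the sum of $a_jY(\lambda_j)e_j$ over the first group has norm at least half the largest $|a_j|D(\lambda_j)$ in that group, and $D(\lambda_j)\ge N^{-1}$. In the second group, $|a_j|\le(2/w)^n[(\LL-t)^nv]$. This proves \eqref{E:star}.

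If $K\ge2$, take $t=0$, $w=2N_0\Lambda$ and $n=\lceil\mu+\kappa w\rceil$. The last term of \eqref{E:star} is absorbed and the lemma follows.

Let now $K<2$, so that $\mu\le\Lambda^{1-1/N}$. Set
\[
J=\lceil(\Lambda/\mu)^{1/3}\rceil,\qquad w=J\mu,\qquad n_1=\lceil2\kappa J\mu\rceil,\qquad n_2=\lceil2\kappa\mu\rceil.
\]
Since $\psi'$ is monotone, there are $0=t_0\le\dots\le t_J=\Lambda$ such that its oscillation on each $(t_{i-1},t_i)$ is at most $\kappa/J$. Suppose, for a contradiction, that
\begin{equation}\label{E:contra}
O(u)<\exp\big(-N_1\kappa\Lambda^{2/3}\mu^{1/3}\log\Lambda\big)[u],
\end{equation}
with $N_1$ large. Apply to $u$ the factors $(\LL-t_i)^{n_1}$, $0\le i\le J$, in any order, and call the result $v$. Each factor multiplies $O$ by at most $(3\Lambda)^{n_1}$, and $Jn_1\le N\kappa\Lambda^{2/3}\mu^{1/3}$. By induction, \eqref{E:contra} and \eqref{E:star} with $n=n_1$ show that each factor multiplies $[\,\cdot\,]$ by at least $w_1^{n_1}\ge1$, where $w_1=w/2N_0$.

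Let $t$ be an eigenvalue at which $v$ has its largest coefficient. Any of the factors can be applied last, so $|t-t_i|\ge w_1$ for every $i$. Hence $\psi_t\le\kappa\mu$ on $[t-w_1,t+w_1]$, and \eqref{E:star} holds at $t$ with $w_1$ and $n_2$. Put $w_2=w_1/2N_0$ and, with the Chebyshev polynomial $T_k$,
\[
q(\lambda)=\frac{T_k\big(1+2\Lambda^{-2}(w_2^2-(\lambda-t)^2)\big)}{T_k\big(1+2\Lambda^{-2}w_2^2\big)},\qquad k=\Big\lceil\frac{2\Lambda n_2\log\Lambda}{w_2}\Big\rceil.
\]
Then $q(t)=1$, $|q|\le1$ on $[t-\Lambda,t+\Lambda]$, and $|q|\le\Lambda^{-n_2}$ when $w_2\le|\lambda-t|\le\Lambda$. Thus
\[
[q(\LL)v]=[v],\qquad[(\LL-t)^{n_2}q(\LL)v]\le w_2^{n_2}[v],\qquad O(q(\LL)v)\le N^kO(v).
\]
Applying \eqref{E:star} to $q(\LL)v$, we get
\[
[u]\le[v]\le2\Lambda^{2n_2}N^k(3\Lambda)^{(J+1)n_1}O(u).
\]
Since $k\le N\kappa J^{-1}\Lambda\log\Lambda$, this contradicts \eqref{E:contra}. The lemma follows, because $\frac23+\frac1{3a}$ tends to $\frac{4+K}6$ as $a\to2/K$.
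\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
We may assume that $\Lambda$ is large and $\|u\|=1$. Fix a disc $\omega'\Subset\omega$. The wave equation has finite speed of propagation, also for measurable coefficients, so
\[
\|\cos(t\sqrt\LL)u\|_{L^2(\omega')}\le N\|u\|_{L^2(\omega)},\quad\text{when }-N^{-1}\le t\le N^{-1}.
\]
The function $\cos(t\sqrt\LL)u$ is entire in $t$, with norm at most $e^{|t|\sqrt\Lambda}$. Lemma \ref{L:prop} and Cauchy's inequalities give
\[
\|\LL^ku\|_{L^2(\omega')}\le N(2k)!\,e^{2\sqrt\Lambda}\|u\|_{L^2(\omega)}^\theta.
\]
Insert this in Lemma \ref{L:disc}, used with a slightly smaller exponent $\beta'$. Only the indices $k\le N\Lambda^{\beta'}$ matter there, because $\|u_k\|\le2^{-k}$. The theorem follows.
\end{proof}

\section{Observability from measurable sets}\label{S:4}

In this section $K<2$ and $\frac{4+K}6<\beta<1$. We keep the notation \eqref{E:vec}, and begin with a three discs inequality for $\mathbf u$ at small scales.

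\begin{lemma}\label{L:three}
There is $N$ such that
\[
\sup_{B_{t/N}(x_0)}|\mathbf u|\le e^{NmL}\sup_{B_{te^{-L}}(x_0)}|\mathbf u|+Ne^{-m}\sup_{B_t(x_0)}|\mathbf u|,
\]
when $u\in\mathcal H_\Lambda$, $B_t(x_0)\subset\Omega$, $m\ge N$, $1\le L\le m/2$ and $N\Lambda t^2\le m^{-4}$.
\end{lemma}

\begin{proof}
Use the coordinates and the cutoff of \eqref{E:cut} in $B_{t/2}(x_0)$, over a cylinder of length $L+2$. The equations for the $u_k$ become $(P+\tilde\rho\,\mathbf Z)\mathbf u=0$, where $0\le\tilde\rho\le1$ and $\mathbf Z$ is a multiple of the shift on $\ell^\infty$, with $\|\mathbf Z\|\le\frac12m^{-4}$.

Apply Lemma \ref{L:key} with the global ellipticity constant of $\A$. For $|z|\le m^{-2}$ we have $|D|\le N$ and $\|X\|\le e^{NmL}\le e^{Nm^2}$. Since $D(0)=1$, $|D|\ge\frac12$ for $|z|\le m^{-4}$. The two constants theorem over half discs extends \eqref{E:k3} to these $z$, with the bound $Ne^{-m}$. Write $X/D=\sum G_kz^k$. By \eqref{E:k1} and \eqref{E:cut},
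\[
\eta\mathbf u=\sum_{k\ge0}G_k\mathbf Z^k(f_0\mathbf u+f_1\mathbf u).
\]
Cauchy's and Caccioppoli's inequalities now give the stated bound for the quadratic mean of each $u_k$ over $B_{2t/N}(x_0)$. The local boundedness of solutions completes the proof.
\end{proof}

\begin{lemma}\label{L:meas}
For each $c>0$ there is $N$ such that
\[
\|u\|\le e^{2\Lambda^\beta}\sup_E|\mathbf u|,\quad\text{when }\Lambda\ge N,\ u\in\mathcal H_\Lambda,\ E\subset\Omega\text{ and }|E|\ge c.
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is real and non-zero and, after halving $c$, that $E$ lies in a fixed compact subset of $\Omega$. Set $j=\lceil\log\Lambda\rceil$ and $b=j^2$. Cover $E$ by squares of side $e^{-b^2}$ from a grid, and divide them repeatedly into $k^2$ equal children, for at most $j(j+1)$ generations. The constant $k$ is fixed below. For such a square $Q$, with center $x_Q$ and side $s_Q$, put
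\[
S_t(Q)=\sup_{B_{ts_Q}(x_Q)}|\mathbf u|,\qquad\NN(Q)=b+\log\frac{S_R(Q)}{S_2(Q)},
\]
where $R$ is a large multiple of the constant in Lemma \ref{L:three}. All sides exceed $e^{-2b^2}$, so Lemma \ref{L:disc} gives
\begin{equation}\label{E:low}
S_2(Q)\ge e^{-\Lambda^\beta}\|u\|\quad\text{and}\quad\NN(Q)\le\Lambda.
\end{equation}
Apply Lemma \ref{L:three} with $m=\lceil\NN(Q)\rceil$ and absorb its last term. For a descendant $Q'$ of $Q$ after $i$ generations, $1\le i\le j$, we get
\begin{equation}\label{E:order}
\log\frac{S_R(Q)}{S_2(Q')}\le N\,i\log k\ \NN(Q).
\end{equation}

Start from a child $Q_0$ containing $x_Q$, and let $Q_{i+1}$ be a child containing a point where $S_R(Q_i)$ is attained. We can take $\lfloor k/4R\rfloor$ such steps within $Q$, and $S_2(Q_{i+1})\ge S_R(Q_i)$. Adding the numbers $\NN(Q_i)-b$ and using \eqref{E:order}, we find a child $Q'$ with
\begin{equation}\label{E:drop}
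\NN(Q')\le b+Nk^{-1}\log k\ \NN(Q).
\end{equation}

Next take $k\ge R$ and a chain of successive children $Q\supset Q^1\supset\dots\supset Q^j$. Since $S_R(Q^{i+1})\le S_2(Q^i)$, \eqref{E:order} shows that at least half of them verify $\NN(Q^i)\le N\log k\ \NN(Q)$. Fix $k$ so large that, by \eqref{E:drop}, each of these has a child $Q'$ with
\[
\NN(Q')\le b+\tfrac14\NN(Q).
\]
A random point of $Q$ thus has at least $j/2$ successive chances, each of conditional probability at least $k^{-2}$, of falling in such a square $Q'$. Stop at the first success and start again from $Q'$. After $j$ rounds, $\NN\le\frac43b+4^{-j}\Lambda\le2b$, and the proportion of points lost is at most $j(1-k^{-2})^{j/2}$. This tends to zero as $\Lambda\to\infty$. Hence there is a square $Q$ with $\NN(Q)\le2b$ and $|E\cap Q|\ge|Q|/N$.

Let $v$ be a component of $\mathbf u$ which attains $S_2(Q)$, and let $\tilde v$ solve $P\tilde v=0$ in $B_{Rs_Q}(x_Q)$ with the same boundary values. Then
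\[
|v-\tilde v|\le N\Lambda s_Q^2S_R(Q)\le e^{-b^2}S_2(Q).
\]
The function $\tilde v$ is a harmonic function composed with a quasiconformal self-map of that disc which fixes the center. The distortion theorems for distances and areas \cite{AIM} allow us to apply Lemma \ref{L:prop}, and it gives $\sup_{E\cap Q}|\tilde v|\ge e^{-Nb}S_2(Q)$. So $\sup_E|\mathbf u|\ge\frac12e^{-Nb}S_2(Q)$, and we conclude with \eqref{E:low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
Let $0\le t_1<t_2\le T$ and $\tau=t_2-t_1\le1$. Assume that the part of $\mathcal D$ over $(t_1+\frac\tau2,t_2)$ has measure at least $c\tau$, and let $\mathcal I$ be the integral of $|u|$ over the part of $\mathcal D$ over $(t_1,t_2)$. Set $\alpha=\beta/(1-\beta)$. We claim that
\begin{equation}\label{E:interp}
\|u(t_2)\|\le e^{N/\tau^\alpha}\,\mathcal I^{\theta}\,\|u(t_1)\|^{1-\theta},
\end{equation}
where $N$ and $\theta\in(0,1)$ depend on $c$ but not on $t_1$, $t_2$.

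Normalize $\|u(t_1)\|=1$. By the theorems of Chebyshev and Fubini, there is $E\subset\Omega$ with $|E|\ge c/2$ such that, for $x\in E$, $|u(x,\cdot)|\le N\mathcal I/\tau$ on a subset of $(t_1+\frac\tau2,t_2)$ of measure at least $\tau/N$. The function $u(x,\cdot)$ is holomorphic for $\re t>t_1$ and bounded there by $N(\re t-t_1)^{-1/2}$. Lemma \ref{L:prop}, rescaled, and Cauchy's inequalities give
\[
|\LL^ku(x,t_2)|\le N\tau^{-1}k!\,(2/\tau)^k\,\mathcal I^\theta,\quad\text{for }x\in E\text{ and }k\ge0.
\]
Let $v$ be the projection of $u(t_2)$ onto $\mathcal H_\Lambda$. For $k\le\tau\Lambda/2$, the function $\lambda^ke^{-\tau\lambda/2}$ decreases for $\lambda\ge\Lambda$, so
\[
(2\Lambda)^{-k}\|\LL^k(u(t_2)-v)\|_{L^\infty(\Omega)}\le N\tau^{-1/2}e^{-\tau\Lambda/2}.
\]
For larger $k$ we use $|v_k|\le N\tau^{-1/2}2^{-k}$. Hence $\sup_E|\mathbf v|\le N\tau^{-1}(\mathcal I^\theta+e^{-\tau\Lambda/3})$. Lemma \ref{L:meas} and Young's inequality now yield
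\[
\|u(t_2)\|\le e^{N/\tau^\alpha}\big(e^{\tau\Lambda/6}\,\mathcal I^\theta+e^{-\tau\Lambda/6}\big).
\]
This holds for $\Lambda\ge N$ and, trivially, for all smaller real $\Lambda$. Choosing $\Lambda$ to balance the two terms gives \eqref{E:interp} with a new $\theta$.

Let $\mathcal D_t=\{x:(x,t)\in\mathcal D\}$ and let $l\in(0,T)$ be a Lebesgue point of $t\mapsto|\mathcal D_t|$ with $|\mathcal D_l|>0$. Take $c=|\mathcal D_l|/4$, and $q\in(0,1)$ with $(1-\theta)q^{-\alpha}<1$. Set $l_k=l+q^k$ and $\tau_k=l_k-l_{k+1}$. There is $k_0$ such that \eqref{E:interp} applies to $(l_{k+1},l_k)$ for all $k\ge k_0$. With $w_k=\exp(-N_1/\tau_k^\alpha)$ and $N_1$ large, it implies
\[
w_k\|u(l_k)\|-w_{k+1}\|u(l_{k+1})\|\le\int_{l_{k+1}}^{l_k}\int_{\mathcal D_t}|u|\,dxdt.
\]
Adding over $k\ge k_0$ and using $\|u(T)\|\le\|u(l_{k_0})\|$ completes the proof.
\end{proof}

The constants in these arguments depend on the coefficients only through the bounds for $\rho$ and the neighborhoods and matrices in \eqref{E:K}. This gives the uniformity stated in Remark \ref{R:1}.

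\section{Applications to control theory}\label{S:5}

Assume \eqref{E:K} with $K<2$ and consider the controlled equation
\begin{equation}\label{E:control}
\begin{cases}
\rho\,\p_tu-\nabla\cdot(\A\nabla u)=1_{\mathcal D}f,&\text{in }\Omega\times(0,T),\\
u=0,&\text{on }\p\Omega\times(0,T),\\
u(0)=u_0,&\text{in }\Omega.
\end{cases}
\end{equation}
Theorem \ref{T:1} and the Hahn--Banach theorem give the following, as in \cite[\S5]{AEWZ}.

\begin{corollary}\label{C:1}
Let $\mathcal D\subset\Omega\times(0,T)$ have positive measure. For each $u_0$ in $L^2(\Omega)$ there is $f$ with $\|f\|_{L^\infty(\mathcal D)}\le N\|u_0\|$ such that the solution to \eqref{E:control} verifies $u(T)=0$.
\end{corollary}

Together with \cite{AlE} and \cite{Fi}, this shows that null controllability holds for all continuous time-independent diffusion matrices precisely in dimensions one and two.

Finally, let $\omega\subset\Omega$ have positive measure, $u_0\ne0$ and $M_0>0$. Let $T^*$ be the least time at which $u_0$ can be steered to zero in \eqref{E:control}, with $\mathcal D=\omega\times(0,T)$ and $|f|\le M_0$. It is finite and attained, by the decay of the energy, Corollary \ref{C:1} and weak compactness.

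\begin{corollary}
The time optimal control is unique and verifies $|f|=M_0$ a.e. in $\omega\times(0,T^*)$.
\end{corollary}

\begin{proof}
We follow \cite{W}. Suppose that an optimal control verifies $|f|\le M_0-\e$ on a subset of $\omega\times(\e,T^*)$ with positive measure. For small $\delta>0$, Corollary \ref{C:1} gives a control supported in that subset which takes the datum $u_0-u(\delta)$, given at time $\delta$, to zero at time $T^*$. Its norm is at most $N\|u_0-u(\delta)\|\le\e$. Adding it to $f$ and translating in time, we steer $u_0$ to zero in time $T^*-\delta$, a contradiction. Uniqueness follows because the average of two optimal controls is optimal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AlE} G. Alessandrini, L. Escauriaza, \emph{Null-controllability of one-dimensional parabolic equations}, ESAIM Control Optim. Calc. Var. 14 (2008), 284--293.

\bibitem{AE} J. Apraiz, L. Escauriaza, \emph{Null-control and measurable sets}, ESAIM Control Optim. Calc. Var. 19 (2013), 239--254.

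\bibitem{AEWZ} J. Apraiz, L. Escauriaza, G. Wang, C. Zhang, \emph{Observability inequalities and measurable sets}, J. Eur. Math. Soc. 16 (2014), 2433--2475.

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{BM} N. Burq, I. Moyano, \emph{Propagation of smallness and control for heat equations}, J. Eur. Math. Soc. 25 (2023), 1349--1377.

\bibitem{CIM} E. B. Curtis, D. Ingerman, J. A. Morrow, \emph{Circular planar graphs and resistor networks}, Linear Algebra Appl. 283 (1998), 115--150.

\bibitem{EMZ} L. Escauriaza, S. Montaner, C. Zhang, \emph{Observations from measurable sets and applications}, arXiv:1406.2435.

\bibitem{Fi} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. 106 (2001), 3078--3086.

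\bibitem{Fo} S. Fomin, \emph{Loop-erased walks and total positivity}, Trans. Amer. Math. Soc. 353 (2001), 3563--3583.

\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{H} A. Haraux, \emph{S\'eries lacunaires et contr\^ole semi-interne des vibrations d'une plaque rectangulaire}, J. Math. Pures Appl. 68 (1989), 457--465.

\bibitem{LBM} K. Le Balc'h, J. Martin, \emph{Quantitative propagation of smallness and spectral estimates for the Schr\"odinger operator}, arXiv:2403.15299.

\bibitem{LR} G. Lebeau, L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{LRR} J. Le Rousseau, L. Robbiano, \emph{Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces}, Invent. Math. 183 (2011), 245--336.

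\bibitem{LM} A. Logunov, E. Malinnikova, \emph{Quantitative propagation of smallness for solutions of elliptic equations}, arXiv:1711.10076.

\bibitem{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili, F. Nazarov, \emph{The Landis conjecture on exponential decay}, arXiv:2007.07034.

\bibitem{LZ} A. L\'opez, E. Zuazua, \emph{Uniform null-controllability for the one-dimensional heat equation with rapidly oscillating periodic density}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002), 543--580.

\bibitem{Mi} L. Miller, \emph{A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups}, Discrete Contin. Dyn. Syst. Ser. B 14 (2010), 1465--1485.

\bibitem{PW} K. D. Phung, G. Wang, \emph{An observability estimate for parabolic equations from a measurable set in time and its applications}, J. Eur. Math. Soc. 15 (2013), 681--703.

\bibitem{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.

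\bibitem{V} S. Vessella, \emph{A continuous dependence result in the analytic continuation problem}, Forum Math. 11 (1999), 695--703.

\bibitem{W} G. Wang, \emph{$L^\infty$-null controllability for the heat equation and its consequences for the time optimal control problem}, SIAM J. Control Optim. 47 (2008), 1701--1720.

\bibitem{WZ} M. Wang, C. Zhang, \emph{Observability from measurable sets for heat equations with bounded space-time potentials}, arXiv:2611.16811.

\bibitem{Z} E. Zuazua, \emph{Controllability and observability of partial differential equations: some results and open problems}, in Handbook of Differential Equations: Evolutionary Equations, vol. III, Elsevier, 2007, 527--621.

\end{thebibliography}
\end{document}
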